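# The Chern number of a two-dimensional superconductor is an invariant of interacting phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gapped free-fermion states in two dimensions carry an integer Chern number ν. We prove that two such states in the same phase have the same ν, when the path between them may contain arbitrary short-range interactions and ancillas and need not respect any symmetry. This was previously known modulo 48. In particular, no stack of p+ip superconductors is trivial, and the group of invertible fermionic phases contains ℤ. The proof shows that a nonzero Chern number obstructs a split property across a ray.

## 1. Introduction

### The problem and previous results

A gapped free-fermion system in the plane has a Chern number ν ∈ ℤ. The p+ip superconductor has ν = 1, and a Chern insulator with Hall conductance c has ν = 2c. Interactions can collapse a free classification, as in the reduction ℤ → ℤ₈ for time-reversal-invariant Majorana chains [FK]. Kitaev [Ki] argued that ν does not collapse, because ν/2 is the chiral central charge of the edge. That argument relies on unproved assumptions about thermal states.

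The following is known.

* If particle number is conserved along the whole path, the Hall conductance is an invariant [HM, BBDF, KS]. This says nothing about paths that break the U(1) symmetry.
* Without symmetry, Sopenko [S1] proved that **ν mod 48** is an invariant. To my knowledge this is the best previous result. It leaves open whether 48 copies of p+ip can be trivialised.
* For bosonic systems, Sopenko [S2] used reflection positivity to define a refined index, which he conjectures to capture the chiral central charge. Fermions are not treated there.
* Several formulas for the chiral central charge have been proposed, for example in [KSKA, Za]. They are not known to give phase invariants, and the modular commutator of [KSKA] can take spurious values [GL].

We prove that the full integer ν is an invariant.

### Definitions

Let $\Lambda=(\mathbb Z+\frac12)^2$ and $K=\ell^2(\Lambda;F)$ with $\dim F<\infty$. Let $\mathcal A$ be the CAR algebra of $K$, with annihilation operators $\mathfrak a(f)$. For $Y\subset\mathbb R^2$, write $\chi_Y$ for the projection onto the sites in $Y$, $\mathcal A_Y$ for the corresponding subalgebra, and $\varphi|_Y$ for the restriction of a state. The upper, lower, left and right half-planes are $U,D,L,R$. We fix two cones
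$$C=\{x_2>4|x_1|\}\subset C'=\{x_2>2|x_1|\}.$$

Throughout, states are even, automorphisms commute with fermion parity, and tensor products are graded. An automorphism of $\mathcal A_Y$, extended by the identity, is *supported in* $Y$. We write $\beta_*\varphi=\varphi\circ\beta^{-1}$. The symbol $\approx$ denotes quasi-equivalence, which for pure states is unitary equivalence.

For $0\le T\le1$, let $\omega_T$ be the gauge-invariant quasi-free state with $\omega_T(\mathfrak a^*(f)\mathfrak a(f'))=\langle f',Tf\rangle$. For a unitary $u$, let $\Gamma(u)$ be the automorphism $\mathfrak a(f)\mapsto\mathfrak a(uf)$. Then $\Gamma(u)_*\omega_T=\omega_{uTu^*}$.

Let $\mathcal E$ be the algebra of operators with $\sup_{x,y}(1+|x-y|)^p\|T(x,y)\|<\infty$ for every $p$. The Chern number of a projection $P\in\mathcal E$ is
$$\operatorname{Ch}(P)=2\pi i\operatorname{Tr}[P\chi_RP,\;P\chi_UP].$$
It is an integer, it is additive under direct sums, and $\operatorname{Ch}(1-P)=-\operatorname{Ch}(P)$ [Ki, Appendix C].

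A *free state* is a pure quasi-free state $\omega$, not necessarily gauge-invariant, whose Majorana two-point matrix $P_{\mu\mu'}=\frac12\omega(c_{\mu'}c_\mu)$ lies in $\mathcal E$. This matrix is a projection, and we set $\nu(\omega)=\operatorname{Ch}(P)$. The ground state of any bounded short-range Bogoliubov–de Gennes Hamiltonian with a spectral gap is a free state. Translation invariance is not assumed.

A *locally generated automorphism* (LGA) is the time-one evolution of a piecewise continuous family of even interactions $\Phi_t$ satisfying
$$\sup_{t,x}\sum_{Y\ni x}(1+\operatorname{diam}Y)^p\|\Phi_t(Y)\|<\infty\quad\text{for all }p.$$
Two states are *in the same phase* if $\omega_1\otimes\varpi_1=\alpha_*(\omega_2\otimes\varpi_2)$, where $\alpha$ is an LGA and $\varpi_1,\varpi_2$ are pure on-site product states of ancillas. The endpoints of a differentiable path of gapped ground states are in the same phase in this sense [BTW].

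### Results

**Theorem 1.** *If two free states $\omega_1,\omega_2$ are in the same phase, then $\nu(\omega_1)=\nu(\omega_2)$.*

Free states are invertible, so the p+ip state has infinite order in the group of invertible phases.

We deduce Theorem 1 from a stronger statement. Say that a state $\omega$ *can be cut* if there are an automorphism $w$ supported in $C$, and states $\sigma_L$ on $\mathcal A_{C'\cap L}$ and $\sigma_R$ on $\mathcal A_{C'\cap R}$, such that
$$(w_*\omega)|_{C'}\approx\sigma_L\otimes\sigma_R. \tag{1}$$
No locality is required of $w$ inside $C$.

**Theorem 2.** *Let $P\in\mathcal E$ be a projection. If $\omega_P$ can be cut, then $\operatorname{Ch}(P)=0$.*

We do not claim that free states exhaust the invertible phases.

### Method

Bourne and Schulz-Baldes [BS] attach a ℤ₂-index to a fermionic chain as follows. The split property makes half-line parity unitarily implementable. The parity of the implementing unitary is the index. For free fermions, it equals the spectral flow under flux insertion.

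Our argument resembles this, with parity replaced by the cyclic permutation of $N$ copies, the symmetry used in [S1]. A cut gives one way to insert a permutation flux, and free-fermion flux insertion gives another. The two differ by an implementable automorphism. We show that its implementer is neutral, following Sopenko's idea [S2] that reflection positivity fixes the charge of a twist defect. Comparing two single fluxes with one double flux then shows that $N$ divides the Chern number, for infinitely many $N$.

## 2. Standard facts and the reduction to Theorem 2

We use the following results.

**(F1)** [PS] Each $\omega_T$ is a factor state, and it is pure if $T$ is a projection. If $T-T'$ is trace class, then $\omega_T\approx\omega_{T'}$.

**(F2)** [Po] If $\varphi\approx\varphi'$ are factor states of $\mathcal A_Y$, then $\|(\varphi-\varphi')|_{Y\setminus B_r}\|\to0$ as $r\to\infty$. Here $B_r$ is the ball of radius $r$ about the origin.

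**(F3)** [ASS, CHO] Let $P,P'$ be projections with $P'-P$ trace class. Then $\operatorname{Tr}(P'-P)$ is an integer and is constant along norm-continuous paths of such pairs. In the Fock representation of $\omega_P$, the vector representing $\omega_{P'}$ has particle number $\operatorname{Tr}(P'-P)$ relative to the vacuum. If $P'=vPv^*$ with $v$ unitary, this integer is the Fredholm index of $PvP+1-P$.

**(F4)** [NO, Og] LGAs form a group. Each LGA factorises as
$$\alpha=\operatorname{Ad}u\circ w_+w_-\,\alpha_L\alpha_R,$$
where $u\in\mathcal A$ is unitary and the other four factors are supported in $C,-C,L,R$ respectively.

We recall why (F4) holds. Deleting the interaction terms that cross the vertical axis gives $\alpha_L\alpha_R$. By the Lieb–Robinson bound, $\alpha(\alpha_L\alpha_R)^{-1}$ is generated by terms that decay rapidly both in their diameter and in their distance from that axis. Those contained in neither $C$ nor $-C$ have summable norms, so deleting them changes the evolution by an inner automorphism.

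Quasi-equivalence of even states is preserved by tensor products. It is also preserved by restriction to the algebra of a subset of the modes. Indeed, for homogeneous $y$ in the complementary algebra, the functional $z\mapsto\varphi(y^*zy)$ on the subalgebra is dominated by $\|y\|^2\varphi$. So the restricted GNS representation is quasi-equivalent to the GNS representation of the restricted state.

**Proof of Theorem 1 from Theorem 2.** Let $P_i$ be the Majorana two-point matrix of $\omega_i$. In the variables $\mathfrak a_\mu=\frac12(c^{(1)}_\mu+ic^{(2)}_\mu)$ we have $\omega_i\otimes\omega_i=\omega_{P_i}$.

For any projection $P\in\mathcal E$, the self-adjoint unitary
$$u_P=\begin{pmatrix}P&1-P\\1-P&P\end{pmatrix}\quad\text{satisfies}\quad u_P(1\oplus0)u_P=P\oplus(1-P). \tag{2}$$
Since $u_P=e^{i\pi(1-u_P)/2}$ with exponent in $\mathcal E$, the automorphism $\Gamma(u_P)$ is an LGA. So $\omega_P\otimes\omega_{1-P}$ is obtained from a product state by an LGA. Also, on-site even unitaries map any pure product state to some $\omega_Q$ with $Q$ a diagonal projection, and then $\operatorname{Ch}(Q)=0$.

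Take two copies of the relation $\omega_1\otimes\varpi_1=\alpha_*(\omega_2\otimes\varpi_2)$ and stack both sides with $\omega_{1-P_2}$. We obtain $\omega_P=\alpha'_*\varpi$, where $P=P_1\oplus(1-P_2)\oplus Q$, $Q$ is diagonal, $\alpha'$ is an LGA, and $\varpi$ is a pure product state. By (F4), $\omega_P$ can be cut, with $w=w_+^{-1}$. Hence $0=\operatorname{Ch}(P)=\nu(\omega_1)-\nu(\omega_2)$. ∎

The rest of the paper proves Theorem 2.

## 3. Canonical purification for fermions

We need a graded version of Woronowicz's purification [Wo]. We give the proofs, because the signs matter.

Let $\mathsf K=\mathsf K_+\oplus\mathsf K_-$ be a separable Hilbert space, and let $S$ be a self-adjoint unitary exchanging the two summands. Use $S$ to identify $\mathsf K=\mathsf K_+\otimes\mathbb C^2$, with Pauli matrices $\tau_1=S,\tau_2,\tau_3$. Let $\mathcal A_\pm=\mathrm{CAR}(\mathsf K_\pm)$. Let $\theta$ be the antilinear $*$-automorphism with $\theta(\mathfrak a(f))=\mathfrak a^*(Sf)$.

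For $x,y\in\mathcal A_+$ of the same parity $|x|\in\{0,1\}$, define the twisted product [JJ]
$$x\diamond y=i^{|x|}\,x\,\theta(y).$$
These elements span a dense subspace of the even algebra. They satisfy
$$(x\diamond y)(x'\diamond y')=xx'\diamond yy',\qquad\theta(x\diamond y)=y\diamond x. \tag{3}$$

Let $\rho$ be a state of $\mathcal A_+$. Let $M$ be the von Neumann algebra generated by its GNS representation, in standard form $(M,\mathcal H,J,\mathcal P)$ [Ha]. Thus $JMJ=M'$, the cone $\mathcal P$ is self-dual, and $xJxJ\mathcal P\subset\mathcal P$ for $x\in M$. Each normal positive functional $\rho'$ has a unique representing vector $\xi_{\rho'}\in\mathcal P$, which depends continuously on $\rho'$. The canonical implementation $Z$ of parity commutes with $J$ and fixes $\xi_{\rho'}$ for every even $\rho'$.

The formulas
$$\pi(x)=x,\qquad\pi(\theta(y))=(iZ)^{|y|}JyJ\qquad(x,y\in\mathcal A_+)$$
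define representations of $\mathcal A_+$ and $\mathcal A_-$ that commute in the graded sense. Hence they define a representation of $\mathrm{CAR}(\mathsf K)$. On even vectors, $\pi(x\diamond y)$ acts as $xJyJ$. The *purification* $\hat\rho$ is the vector state of $\xi_\rho$. It restricts to $\rho$ on $\mathcal A_+$.

**Lemma 3.**

(a) *We have $\hat\rho\circ\theta=\overline{\hat\rho}$. If $w$ is an automorphism of $\mathcal A_+$, the purification of $w_*\rho$ is $(w\,\theta w\theta)_*\hat\rho$.*

(b) *For a decomposition $\mathsf K_+=\mathsf K_1\oplus\mathsf K_2$, the purification of $\rho_1\otimes\rho_2$ is $\hat\rho_1\otimes\hat\rho_2$. If $\rho$ is pure, then $\hat\rho=\rho\otimes\overline{\rho\circ\theta}$.*

(c) *Let $h=h_+\tau_3+b\,\tau_2$ be bounded and invertible, with $h_+=h_+^*$ and $b\ge0$. Let $P$ be its negative spectral projection. Then $\omega_P$ is a purification.*

(d) *Let $\rho\approx\rho'$ be factor states. Then $\hat\rho$ and $\hat\rho'$ are represented by even vectors $\xi,\xi'$ in one irreducible representation $\pi$, and $\langle\xi,\pi(x\diamond x)\xi'\rangle\ge0$ for all homogeneous $x\in\mathcal A_+$.*

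*Proof.* (a) The form $(x,y)\mapsto\hat\rho(x\diamond y)$ is positive, hence Hermitian. With (3) this gives the first claim. The second follows from uniqueness of the standard form.

(b) We reduce to finite dimensions with the variational formula of [PW]:
$$\hat\rho(x\diamond x)=\frac1\pi\int_0^\infty\inf_{y\in\mathcal A_+}\Big[\rho\big((x-y)^*(x-y)\big)+t^{-1}\rho(yy^*)\Big]\frac{dt}{\sqrt t}. \tag{4}$$
To verify it, first let $\rho$ be faithful on $M$, with modular operator $\Delta$. The left side is $\langle x\xi_\rho,\Delta^{1/2}x\xi_\rho\rangle$. The infimum is $\langle x\xi_\rho,\Delta(\Delta+t)^{-1}x\xi_\rho\rangle$, because $\mathcal A_+\xi_\rho$ is a core for $\Delta^{1/2}$. The spectral theorem gives (4). In general, add $\varepsilon$ times a faithful normal even state and let $\varepsilon\downarrow0$.

Now exhaust $\mathsf K_+$ by increasing finite-dimensional subspaces. By (4), dominated convergence and polarisation, the purifications of the restrictions of $\rho$ converge to $\hat\rho$ on each of the corresponding finite-dimensional algebras.

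In finite dimensions, identifying $\rho$ with its density matrix,
$$\hat\rho(x\diamond y)=\operatorname{Tr}(\rho^{1/2}x\rho^{1/2}y^*). \tag{5}$$
Take $\rho=\rho_1\otimes\rho_2$, $x=x_1x_2$ and $y=y_1y_2$, with homogeneous factors. If $|x_1|\ne|y_1|$, both (5) and $(\hat\rho_1\otimes\hat\rho_2)(x\diamond y)$ vanish. Otherwise (5) factorises, and the two agree by (3). This proves the first claim.

If $\rho$ is pure, $M$ is a type I factor and (5) holds with a rank-one density matrix. It gives $\rho(x)\overline{\rho(y)}$, which proves the second claim.

(c) We first show that the purification of $\omega_T$ is the quasi-free state with projection
$$\begin{pmatrix}T&i\sqrt{T-T^2}\\-i\sqrt{T-T^2}&1-T\end{pmatrix}. \tag{6}$$
For one mode, with $\mathfrak n=\mathfrak a^*\mathfrak a$, formula (5) gives the value $T$ on each of $\mathfrak n\diamond1$, $1\diamond\mathfrak n$ and $\mathfrak n\diamond\mathfrak n$. So the state has exactly one particle. It gives $\sqrt{T-T^2}$ on $\mathfrak a^*\diamond\mathfrak a^*$, which fixes the off-diagonal entry as in (6). The finite-dimensional case follows by diagonalising $T$ and using (b). The general case follows by exhaustion, since the compressions of $T$ converge strongly.

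Next let $B=h_++ib$. A rotation of the Pauli matrices turns $h$ into $\begin{pmatrix}0&B^*\\B&0\end{pmatrix}$. So $B$ is invertible, and
$$\operatorname{sgn}h=(\operatorname{Re}u)\tau_3+(\operatorname{Im}u)\tau_2,\qquad u=B|B|^{-1}=\frac2\pi\int_0^\infty(B^*+t^2B^{-1})^{-1}\,dt.$$
Taking the adjoint or the inverse reverses the sign of a semidefinite imaginary part. Since $\operatorname{Im}B\ge0$, we get $\operatorname{Im}u\ge0$. As $u$ is unitary, $\operatorname{Im}u=\sqrt{1-(\operatorname{Re}u)^2}$. Thus $P=\frac12(1-\operatorname{sgn}h)$ has the form (6), with $T=\frac12(1-\operatorname{Re}u)$.

(d) Use the common algebra $M$, and take $\xi=\xi_\rho$, $\xi'=\xi_{\rho'}$. The inequality holds because $xJxJ\xi'\in\mathcal P$.

For irreducibility, let $A$ commute with $\pi$. We may assume $A$ is homogeneous, and we have $A\in M'$. If $A$ is even, it also commutes with $JMJ=M'$, so it is a scalar. If $A$ is odd, then $ZA$ commutes with $JMJ$, so $ZA\in M$. Hence $A$ commutes with $(ZA)^*=A^*Z$. This says $AA^*+A^*A=0$, so $A=0$. ∎

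## 4. Free-fermion lemmas

For $Y\in\{U,D,L,R\}$ and $A,B\in\mathcal E$, write $A\equiv_YB$ if the two operators agree deep inside $Y$:
$$\sup_{x,y}\big(1+|x-y|+\operatorname{dist}(x,Y^c)\big)^p\,\|(A-B)(x,y)\|<\infty\quad\text{for all }p.$$
For example, $\chi_Y\equiv_Y1$. This relation is congruence modulo a two-sided $*$-ideal of $\mathcal E$.

The algebra $\mathcal E$ is closed under inversion and holomorphic functional calculus [Ja]. By the resolvent identity, $\equiv_Y$ is therefore preserved by exponentials, and by taking negative spectral projections of invertible self-adjoint operators.

If $A\equiv_YB$ for all four half-planes, the matrix entries of $A-B$ are summable, so **$A-B$ is trace class**. We use this repeatedly.

### Flux insertion inside the upper half-plane

Let $P\in\mathcal E$ be a projection. We dress the charge of a quadrant, in the spirit of [Ki, BBDF]. Put
$$\bar X=P\chi_RP+(1-P)\chi_R(1-P),\qquad q=\chi_{U\cap R}+\chi_C(\bar X-\chi_R)\chi_C,\qquad v_k=e^{ikq}.$$
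The operator $\bar X$ commutes with $P$. The operator $q$ commutes with $\chi_C$ and equals $\chi_{U\cap R}$ outside $C$.

**Lemma 4.**

(a) *We have $v_kPv_k^*\equiv_YP$ for $Y=U,D,L$, and $v_kPv_k^*\equiv_Re^{ik\chi_U}Pe^{-ik\chi_U}$.*

(b) *For $Y\subset U$, the operator $\chi_Y(v_kPv_k^*-P)\chi_Y$ is trace class.*

(c) *The operator $v_{\pm2\pi}Pv_{\pm2\pi}^*-P$ is trace class, with trace $\pm\operatorname{Ch}(P)$.*

(d) *If $P'\in\mathcal E$ is a projection with $P'\equiv_UP$, then $\operatorname{Ch}(P')=\operatorname{Ch}(P)$.*

*Proof.* We have $\bar X\equiv_L0$ and $\bar X\equiv_R1$, so $\bar X-\chi_R$ decays rapidly away from the vertical axis. Since $x_2\le4|x_1|$ outside $C$, it follows that $(1-\chi_C)(\bar X-\chi_R)\equiv_U0$. Therefore
$$q\equiv_U\bar X,\qquad q\equiv_D0,\qquad q\equiv_L0,\qquad q\equiv_R\chi_U.$$
This gives (a). Part (b) and the trace-class claim in (c) follow from (a).

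Put $A=P\chi_RP$, $B=P\chi_UP$ and $z=e^{2\pi iA}=Pe^{2\pi i\bar X}+1-P$. Then $z\equiv_L1$ and $z\equiv_R1$, so $z\chi_Uz^*-\chi_U$ is trace class. Consider the operators
$$Pv_{2\pi}P+1-P\qquad\text{and}\qquad\chi_Uz\chi_U+\chi_D. \tag{7}$$
Both are congruent to $z$ in $U$, and to $1$ in $D$, $L$ and $R$. So they have the same Fredholm index, and (F3) gives
$$\operatorname{Tr}(v_{2\pi}Pv_{2\pi}^*-P)=\operatorname{Tr}(z\chi_Uz^*-\chi_U).$$
The compression of $z\chi_Uz^*-\chi_U$ by $1-P$ is zero. Its compression by $P$ is
$$zBz^*-B=\int_0^{2\pi}e^{itA}\,i[A,B]\,e^{-itA}\,dt,$$
which has trace $\operatorname{Ch}(P)$. This proves (c) for $+2\pi$. Conjugating by $v_{-2\pi}$ gives the other sign.

For (d), replacing $P$ by $P'$ changes the second operator in (7) by a trace-class operator. Its index, which is the Chern number, does not change. ∎

### A reflection-positive model

Let $S$ be the reflection $(x_1,x_2)\mapsto(x_1,-x_2)$ on $K$, with positive half $\chi_UK$. Given a projection $P_0\in\mathcal E$, define on $\chi_UK$
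$$T=\chi_UP_0\chi_U,\qquad h_+=1-2T,\qquad d=T-T^2,\qquad b_L=d\chi_Ld,\qquad b_R=d\chi_Rd.$$
In the block notation of Section 3, set
$$h(k)=\begin{pmatrix}h_+&-i(b_L+e^{ik}b_R)\\ i(b_L+e^{-ik}b_R)&-h_+\end{pmatrix}.$$
The operator $d=\chi_UP_0\chi_DP_0\chi_U$ decays rapidly away from the horizontal axis, so $h(k)\in\mathcal E$.

**Lemma 5.** *The operator $h(k)$ is invertible for $|k|<\pi$. Let $P(k)$ be its negative spectral projection, let $P=P(0)$, and construct $v_k$ from $P$. Then:*

(a) *We have $\operatorname{Ch}(P)=\operatorname{Ch}(P_0)$ and $\omega_P|_{C'}\approx\omega_{P_0}|_{C'}$. The state $\omega_P$ is a purification.*

(b) *For $|k|<\pi$, the operator $P(k)-v_kPv_k^*$ is trace class, with trace zero.*

*Proof.* We have $h(0)=h_+\tau_3+d^2\tau_2$ and $h(0)^2=(1-2T)^2+(T-T^2)^4$. This is strictly positive, so $h(0)$ is invertible.

Conjugating $h(k)$ by $e^{-ik\chi_U/2}$ gives
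$$h'=h_+\tau_3+\cos(k/2)\,d^2\tau_2+\sin(k/2)(b_R-b_L)\tau_1,$$
so that
$$\tau_2h'+h'\tau_2=2\cos(k/2)\,d^2.$$
Suppose that $|k|<\pi$ and $h'f_n\to0$ for unit vectors $f_n$. The last identity gives $df_n\to0$. Hence $b_Lf_n\to0$ and $b_Rf_n\to0$, and so $h(0)f_n\to0$. This is impossible, so $h(k)$ is invertible.

(a) Since $h(0)\equiv_U1-2P_0$, we have $P\equiv_UP_0$. In particular $\chi_{C'}(P-P_0)\chi_{C'}$ is trace class. Apply Lemma 4(d), (F1) and Lemma 3(c).

(b) We have $h(k)\equiv_Yh(0)$ for $Y=U,D,L$, and $h(k)\equiv_Re^{ik\chi_U}h(0)e^{-ik\chi_U}$. By Lemma 4(a), $P(k)-v_kPv_k^*$ is trace class. Both projections are norm-continuous on $(-\pi,\pi)$ and they agree at $k=0$. Apply (F3). ∎

### Gluing

**Lemma 6.** *Let $P\in\mathcal E$ be a projection. Let $\varphi$ be a pure state with $\varphi|_Y\approx\omega_P|_Y$ for both $Y=C'$ and $Y=C^c$. Then $\varphi\approx\omega_P$.*

*Proof.* Put $\varphi'=\varphi\otimes\omega_{1-P}$ and $\omega'=\omega_P\otimes\omega_{1-P}$. Both are pure, and they are quasi-equivalent on $C'$ and on $C^c$.

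Let $e_\mu$ be an on-site orthonormal basis adapted to $K\oplus K$, with $e_\mu$ located at $x_\mu$. Put $f_\mu=u_Pe_\mu$. By (2), one of the projections $\mathfrak a^*(f_\mu)\mathfrak a(f_\mu)$ and $\mathfrak a(f_\mu)\mathfrak a^*(f_\mu)$ has expectation $1$ in $\omega'$. Call it $p_\mu$. These projections commute, and $\omega'$ is the only state in which they all have expectation $1$.

Let $C''=\{x_2>3|x_1|\}$. Let $I$ be a finite set of indices located outside $B_{2r}$. Assume first that they all lie in $C''$, and put $Y=C'$, or that they all lie outside $C''$, and put $Y=C^c$. In either case, the distance from $x_\mu$ to the complement of $Y\setminus B_r$ is at least a fixed multiple of $|x_\mu|$.

Replace each $f_\mu$ by $\chi_{Y\setminus B_r}f_\mu$ in $\prod_{\mu\in I}p_\mu$. The result is a contraction localised in $Y\setminus B_r$. The change in norm is at most
$$2\sum_{\mu\in I}\|(1-\chi_{Y\setminus B_r})f_\mu\|.$$
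Since $u_P\in\mathcal E$, this tends to $0$ as $r\to\infty$, uniformly in $I$. By (F2), $\varphi'(\prod_Ip_\mu)\to1$ uniformly in $I$. Combining the two cases gives the same conclusion for all finite $I$ outside $B_{2r}$.

For large $r$, the GNS space of $\varphi'$ therefore contains a nonzero vector fixed by every $p_\mu$ outside $B_{2r}$. Acting with the matrix algebra of the finitely many remaining modes, we obtain a nonzero vector fixed by all $p_\mu$. It represents $\omega'$, so $\varphi'\approx\omega'$. Now restrict to the first factor. ∎

## 5. Proof of Theorem 2

Suppose that $\omega_{P_0}$ can be cut, using an automorphism $w$. Let $P$ be the projection of Lemma 5 and put $\psi=\omega_P$. By Lemma 5(a), the state $\psi$ satisfies (1) with the same $w$, and it suffices to prove $\operatorname{Ch}(P)=0$.

### Copies and charges

Fix $N=4l+1$ with $l\ge1$, and put $\zeta=e^{2\pi i/N}$. We work on $\mathrm{CAR}(K\otimes\mathbb C^N)$ with the state $\Psi=\psi^{\otimes N}$. An automorphism of $\mathcal A$ acts on all copies at once and keeps its name.

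Let $s$ be the shift $e_j\mapsto e_{j-1}$ on $\mathbb C^N$, with $j\in\mathbb Z_N$. Let $g=\Gamma(1\otimes s)$, and let $g_Y$ be its part supported in $Y$. Below, $\bigoplus_m$ is the decomposition into the eigenspaces $s=\zeta^m$, with $|m|\le2l$.

Let $\varphi\approx\varphi'$ be pure $g$-invariant states. In their common representation, a unitary $G$ implements $g$, and both state vectors are eigenvectors of $G$. Let $[\varphi':\varphi]$ be the ratio of their eigenvalues. It is an $N$-th root of unity. It is multiplicative along chains of states, and it is unchanged when an automorphism commuting with $g$ is applied to both states.

Define the group
$$\mathcal G=\{\beta:\ \beta g=g\beta,\ \ \beta_*\Psi\approx\Psi\},\qquad\kappa(\beta)=[\beta_*\Psi:\Psi].$$
If $V$ implements $\beta\in\mathcal G$, then $GVG^*=\kappa(\beta)V$. Hence **$\kappa$ is a homomorphism**. It is the analogue of the parity of the implementer in [BS].

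### Two ways to insert flux

For $a\in\{1,2\}$, let $k^a_m\in(-\pi,\pi)$ be defined by $e^{ik_m^a}=\zeta^{am}$. This is possible because $N$ is odd. Put
$$\gamma_a=\Gamma\Big(\bigoplus_mv_{k^a_m}\Big),\qquad\Omega_a=\omega_{\bigoplus_mP(k_m^a)}.$$
By Lemma 5(b), (F1) and (F3),
$$\gamma_{a*}\Psi\approx\Omega_a,\qquad[\gamma_{a*}\Psi:\Omega_a]=1. \tag{8}$$
The cut provides a second flux insertion $\eta$, which we compare with the first:
$$\eta=w^{-1}g_{U\cap R}\,w,\qquad\beta_a=\eta^{-a}\gamma_a.$$
All these automorphisms are supported in $U$ and commute with $g$.

### Step 1. The automorphisms $\beta_a$ belong to $\mathcal G$

Both $\eta^a$ and $\gamma_a$ preserve the algebra of $C$, and both act as $g_{U\cap R}^a$ outside $C$. So $\beta_a$ is supported in $C$, and $\beta_{a*}\Psi=\Psi$ on $C^c$.

Both also preserve the quasi-equivalence class of $\Psi|_{C'}$. For $\gamma_a$ this follows from Lemma 4(b) and (F1). For $\eta$, relation (1) gives $\Psi|_{C'}\approx w^{-1}_*(\sigma_L\otimes\sigma_R)^{\otimes N}$, and the latter state is $\eta$-invariant. Lemma 6 now gives $\beta_{a*}\Psi\approx\Psi$. Equivalently,
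$$\eta^a_*\Psi\approx\gamma_{a*}\Psi. \tag{9}$$

### Step 2. A reflection-symmetric cut

Let $\rho=(w_*\psi)|_U$, which is a factor state by (F1). Let $\rho_L$ and $\rho_R$ be its restrictions to $U\cap L$ and $U\cap R$.

By (9) and Lemma 4(b), $(\eta_*\Psi)|_U\approx\Psi|_U$. Applying $w_*$ gives $(g_{U\cap R})_*\rho^{\otimes N}\approx\rho^{\otimes N}$. Restricting to one copy gives
$$\rho_L\otimes\rho_R\approx\rho.$$

Put $W=w\,\theta w\theta$. Since $\psi$ is a purification, Lemma 3(a) gives $W_*\psi=\hat\rho$. By Lemma 3(b) and (d), the state $\psi'=\hat\rho_L\otimes\hat\rho_R$ is pure and equivalent to $W_*\psi$. Its factors are states of $\mathcal A_L$ and $\mathcal A_R$, and they are pure because their product is.

For $a=0,1,2$, define
$$\Xi_a=\big(W^{-1}g_{U\cap R}^a\big)_*\,\psi'^{\otimes N}.$$
The states $\Xi_0$ and $\Psi$ are $N$-th tensor powers of equivalent pure states. As $N$ is odd, the $N$-th tensor power of a homogeneous vector is cyclically invariant. So $[\Xi_0:\Psi]=1$.

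Since $\theta w\theta$ is supported in $D$, we have $\eta=W^{-1}g_{U\cap R}W$, and hence $\Xi_a=\eta_*^a\Xi_0$. With (8) and (9), this gives
$$[\Xi_a:\eta^a_*\Psi]=1,\qquad\Xi_a\approx\Omega_a\qquad(a=1,2). \tag{10}$$

### Step 3. The relative charge $[\Omega_a:\Xi_a]$ is 1

The number $a$ is invertible modulo $N$. Relabelling the copies by $e_j'=e_{aj}$ turns $s^a$ into the unit shift, and a relative charge is trivial for $g^a$ exactly when it is trivial for $g$. So it suffices to treat $a=1$.

**The covering surface.** The state $\Omega_1$ is the ground state of the invertible operator
$$H=\bigoplus_mh(k_m^1)=\begin{pmatrix}h_+&-i(b_L+b_R\otimes s)\\ i(b_L+b_R\otimes s^{-1})&-h_+\end{pmatrix}.$$
Write $U_j,D_j$ for the half-planes of copy $j$. Then $H$ couples $U_j$ to $D_j$ through $b_L$, and to $D_{j+1}$ through $b_R$. So the $2N$ half-planes form a cycle
$$\dots,\ D_0,\ U_0,\ D_1,\ U_1,\ D_2,\ \dots$$
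which $g$ rotates by two steps.

Let $\mathsf S$ be $S$ combined with $j\mapsto-j$, and let $\Theta$ be the associated antilinear automorphism from Section 3. Write $N=2n+1$. As the positive half take
$$U_0,\ D_1,\ U_1,\ \dots,\ D_n,\ U_n.$$
The reflection $\mathsf S$ exchanges this half with its complement.

**Both states are purifications for $\mathsf S$.** Since $j\mapsto-j$ conjugates $s$ to $s^{-1}$, we have $\mathsf SH\mathsf S=-H$. Only two couplings join the halves: the one from $D_0$ to $U_0$, and the one from $D_{-n}=D_{n+1}$ to $U_n$. After identifying the halves by $\mathsf S$, the off-diagonal block of $H$ is therefore $-ib'$, where $b'$ equals $b_L$ on $U_0$, $b_R$ on $U_n$, and zero elsewhere. As $b'\ge0$, Lemma 3(c) shows that $\Omega_1$ is a purification.

The state $(g_{U\cap R})_*\psi'^{\otimes N}$ is a product of $2N$ pure states. There is a copy of $\hat\rho_L$ on the left part of each pair $(U_j,D_j)$, and a copy of $\hat\rho_R$ on the right part of each pair $(U_j,D_{j+1})$.

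Two of these factors cross the mirror. Each has its upper half-plane on the positive side, so each is a purification. Every other factor lies in a single half. By Lemma 3(a), these other factors come in pairs $\varphi$ and $\overline{\varphi\circ\Theta}$. By Lemma 3(b), the whole product is a purification.

Finally, $W$ preserves the algebra of each half-plane and commutes with $\Theta$. So $\Xi_1$ is a purification by Lemma 3(a).

**A positive functional.** By (10) and (F1), the restrictions of $\Omega_1$ and $\Xi_1$ to the positive half are quasi-equivalent factor states. Lemma 3(d) provides even vectors $\xi,\xi'$ that represent $\Omega_1,\Xi_1$ in one irreducible representation. Put $f(z)=\langle\xi,\pi(z)\xi'\rangle$ and $\lambda=[\Omega_1:\Xi_1]$. Then $f\ne0$ by irreducibility, $f$ vanishes on odd elements, and
$$f(x\diamond x)\ge0,\qquad f\circ g=\lambda^{-1}f.$$
To prove $\lambda=1$, it suffices to find a $g$-invariant element on which $f$ is nonzero. We use the chessboard argument of [FILS].

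**Repeated reflection.** Fix ordered Majorana generators of $\mathcal A_U$, and let $c_I$ be the ordered product over a finite index set $I$. A *configuration* assigns a finite set $I$ to each of the $2N$ half-planes. Its monomial is the product of the corresponding copies of $c_I$ on upper half-planes and of $\theta(c_I)$ on lower ones. It is defined up to sign.

Call a configuration *active* if $f$ is nonzero on its monomial. Monomials span a dense subspace, so active configurations exist. Rotation by $g$ preserves activity.

An active monomial is even, so up to a phase it equals $x\diamond y$, with $x,y$ monomials in the positive half. The Cauchy–Schwarz inequality gives
$$0<|f(x\diamond y)|^2\le f(x\diamond x)\,f(y\diamond y).$$
Thus, if we keep either half of an active configuration and replace the other half by its mirror image, the result is active. Because $N$ is odd, every block of $N$ consecutive half-planes is a $g$-rotation of the positive half or of the negative half. So the same operation is allowed for every such block.

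Choose an active configuration with the longest possible run of consecutive equal entries, and let $t$ be its length. Suppose $t<2N$. Take a block of $N$ half-planes that shares an end with the run and contains $\min(t,N)$ of its entries. Reflecting this block gives an active configuration with a run of length at least $2\min(t,N)>t$, a contradiction.

So some constant configuration is active. Its monomial is, up to sign, $\prod_j(c_I\theta(c_I))^{(j)}$. The factors are even and commute, so this element is $g$-invariant. Hence $\lambda=1$.

### Step 4. Two single fluxes against one double flux

By (8), Step 3 and (10),
$$\kappa(\beta_a)=[\gamma_{a*}\Psi:\eta_*^a\Psi]=[\gamma_{a*}\Psi:\Omega_a]\,[\Omega_a:\Xi_a]\,[\Xi_a:\eta^a_*\Psi]=1.$$

The automorphism $\tilde\eta=W^{-1}g_RW$ commutes with $g$ and fixes $\Xi_0\approx\Psi$. So $\tilde\eta\in\mathcal G$. It is the product of $\eta$ and an automorphism supported in $D$. Since $\beta_1$ is supported in $U$,
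$$\eta^{-1}\beta_1\eta=\tilde\eta^{-1}\beta_1\tilde\eta\in\ker\kappa.$$
Using $\gamma_a=\eta^a\beta_a$, we conclude that
$$\gamma_2^{-1}\gamma_1^2=\beta_2^{-1}\,(\eta^{-1}\beta_1\eta)\,\beta_1\in\ker\kappa. \tag{11}$$

The left side of (11) is quasi-free, so we can compute its charge directly. We have $2k^1_m-k^2_m=2\pi\epsilon_m$, where $\epsilon_m=\operatorname{sgn}m$ for $l<|m|\le2l$ and $\epsilon_m=0$ for $|m|\le l$. Thus
$$\gamma_2^{-1}\gamma_1^2=\Gamma\Big(\bigoplus_mv_{2\pi\epsilon_m}\Big).$$
By Lemma 4(c) and (F3), this automorphism changes the particle number in sector $m$ by $\epsilon_m\operatorname{Ch}(P)$. Each particle in that sector has charge $\zeta^m$. So (11) says that
$$\operatorname{Ch}(P)\sum_mm\,\epsilon_m\equiv0\pmod N.$$
The sum is
$$\sum_mm\,\epsilon_m=2\sum_{m=l+1}^{2l}m=l(3l+1)\equiv-l^2\pmod{4l+1}.$$
Since $l$ is coprime to $4l+1$, the number $4l+1$ divides $\operatorname{Ch}(P)$. This holds for every $l\ge1$, so $\operatorname{Ch}(P)=0$. ∎

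**Remark.** Without Step 3 one would know only that $\kappa(\beta_1)=\kappa(\beta_2)^2=\zeta^j$ for some $j$. Step 4 would then give $24j\equiv-\operatorname{Ch}(P)\pmod N$, which is no constraint when $N$ is prime to 6. Reflection positivity forces $j=0$, and this is what takes the argument from a residue of ν to ν itself.
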